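\documentclass[12pt]{article}

\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Uc}{U^{\mathrm c}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\tr}{tr}

\title{Asymptotic completeness for generic many-body discrete
Schr\"odinger operators in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks
\maketitle

\begin{abstract}
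We study $N$ quantum particles on $\Z^d$ with the discrete Laplacian as kinetic
energy and with exponentially decaying, translation invariant interactions of
arbitrary strength. We prove that there is a dimension $d_0$, independent of $N$,
such that for $d\ge d_0$ almost every such system is asymptotically complete at all
energies. Here ``almost every'' refers to finitely many cluster hopping amplitudes,
which may be arbitrarily small. Nothing is assumed about bound states or threshold
resonances of subsystems, and bosons and fermions are included. For $N\ge3$ we also
show that, at every total quasi-momentum, there is no singular continuous spectrum
and the number of eigenvalues is finite.
\end{abstract}

\section{Introduction}

Let $\triangle$ be the discrete Laplacian on $\Z^d$, so that $-\triangle$ is the
Fourier multiplier with symbol
\[
\Theta(k)=4\sin^2(k_1/2)+\dots+4\sin^2(k_d/2),\quad k\in\T^d.
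\]
A system of $N$ particles on the lattice is described by the operator
\begin{equation}\label{eq:intro}
H=-\sum_{j=1}^N\triangle_j+\sum_{B\subset\{1,\dots,N\},\ |B|\ge2}V_B
\quad\text{on }\ell^2\bigl((\Z^d)^N\bigr),
\end{equation}
where $V_B$ is a translation invariant interaction that decays as the particles of
$B$ separate. The system is \emph{asymptotically complete} if every state becomes,
for large times, a superposition of freely moving bound clusters. Our aim is to prove
this for every $N$ and almost every exponentially decaying interaction, once $d$
exceeds an absolute constant.

The obstacle lies at the thresholds. For one particle, Ito and Jensen \cite{IJ}
showed that at each threshold $4q$ the branching part of the resolvent at $4q+w$ is
an analytic multiple of $w^{(d-2)/2}$, with a further factor $\log w$ for even $d$.
The free singularities are therefore mild in high dimensions. For \eqref{eq:intro},
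however, the thresholds are produced by the energy bands of the bound clusters. Since
there is no Galilean invariance, these bands are unknown functions of the
quasi-momentum. They may cross, enter the continuous spectrum or turn into narrow
resonances. An energy cutoff does not avoid these phenomena, because the other
particles can take up energy and momentum.

Our proof never examines the bands. In place of a bound cluster we use the part of
the propagator in which the cluster is connected by interactions on each of many
consecutive time intervals. We call this part a \emph{line}. The proof is an induction
on the number $n$ of particles, in three steps.
\begin{itemize}
\item If lines of fewer than $n$ particles disperse, so do the full connected
propagators of fewer than $n$ particles. Only two powers of time are lost, whatever
$n$ is. This implies completeness for $n$ particles.
\item It also implies that a weak absorbing potential makes an $n$-particle line
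negligible.
\item Averaging over a real hopping amplitude has the same effect as such absorption,
by a deformation of contour. Hence $n$-particle lines disperse for almost every
amplitude, again with the original exponent.
\end{itemize}
The recovery of the exponent in the last step makes the dimension independent of $N$.

We now review earlier work. On $\R^d$ with quadratic kinetic energy, short-range
completeness is the theorem of Sigal and Soffer \cite{SS}, see also Graf \cite{Gr}.
It was preceded by results for weak coupling \cite{IO}, and by results under generic
spectral assumptions on the subsystems \cite{Si,Ha}. For non-quadratic kinetic
energies, and in particular on the lattice, Bachmann, Dybalski and Naaijkens
\cite[Section 7.2]{BDN} record the problem as open beyond two-body scattering. Graf
and Schenker \cite{GS} treated two magnons in the Heisenberg model, and the
Heisenberg chain can be handled by the Bethe ansatz \cite{BT}. Derezi\'nski \cite{De}
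and G\'erard \cite{Ge} proved Mourre estimates for certain non-quadratic kinetic
energies. Soffer and Wu \cite{SW} proved completeness for three quasi-particles in
$\R^3$ under assumptions on the pairs, which include local decay estimates and the
absence of threshold eigenvalues and resonances at every momentum. For one particle
in a potential on $\Z^d$, thresholds are studied in \cite{NT,CHY}. We know of no
earlier completeness theorem at all energies for four or more lattice particles,
apart from weakly coupled or exactly solvable systems.

Several of our tools are classical. These are the Weinberg--van Winter equation
\cite{We}, the observation of Iorio and O'Carroll \cite{IO} that successive collisions
with different partners are controlled by a one-particle dispersive estimate, and the
combination of Cook's method with the RAGE theorem due to Enss \cite{En}, see
\cite{RS}. The last step is related to spectral averaging \cite{SiW}, and to moment
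estimates for oscillatory integrals with random phases \cite{CG}.

\section{Setting and result}

\subsection{Many-body discrete Schr\"odinger operators}

For $S\subset\{1,\dots,N\}$ let $\mathcal H_S=\ell^2((\Z^d)^S)$. An operator on
$\mathcal H_B$, $B\subset S$, is also regarded as an operator on $\mathcal H_S$. We
write $|\cdot|$ for the maximum norm, $\jb t=1+|t|$, and
\[
\rho_S(x)=\max_{i,j\in S}|x_i-x_j|.
\]
Let $K_S$ be the total quasi-momentum of the particles of $S$, with values in $\T^d$.
The measure on $\T^d$ is normalized to $1$. An operator on $\mathcal H_S$ is
\emph{translation invariant} if it commutes with $K_S$. It is then a direct integral
of \emph{fibers}, indexed by $K\in\T^d$, which act on the $\ell^2$ space of
configurations modulo translations.

Fix $\alpha>0$. For each $B$ with $|B|\ge2$ let $V_B^0$ be a self-adjoint translation
invariant operator on $\mathcal H_B$ whose matrix satisfies, for some $C$,
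\begin{equation}\label{eq:decay}
|V^0_B(x,y)|\le C\e^{-\alpha(\rho_B(x)+\rho_B(y)+|x-y|)}.
\end{equation}
For instance, we may take exponentially decaying pair potentials of any size, and
$V_B^0=0$ for $|B|\ge3$. For a real symmetric $d\times d$ matrix $\Lambda$ set
\[
\phi_\Lambda(k)=\sum_{\mu,\nu=1}^d\Lambda_{\mu\nu}\cos k_\mu\cos k_\nu .
\]
Given such matrices $\Lambda_2,\dots,\Lambda_N$, define
\begin{equation}\label{eq:V}
V_B=V_B^0+\phi_{\Lambda_{|B|}}(K_B)W_B,\quad W_B=\e^{-2\alpha\rho_B},\quad
H_S=-\sum_{j\in S}\triangle_j+\sum_{B\subset S}V_B.
\end{equation}
The added term lets the particles of $B$ hop together by at most two steps. It also
satisfies \eqref{eq:decay}.

The members of a partition $a$ of $S$ are called \emph{clusters}, and $a$ is
\emph{proper} if $a\neq\{S\}$. Let $P_A$ be the direct integral over $K$ of the
projections onto the pure point subspaces of the fibers $H_A(K)$. Thus $P_A=1$ if
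$|A|=1$. We set
\[
H_a=\sum_{A\in a}H_A,\quad P_a=\prod_{A\in a}P_A,\quad H=H_{\{1,\dots,N\}}.
\]
Our main result is the following.

\begin{theorem}\label{thm:main}
There is an absolute constant $d_0$ with the following property. Let $d\ge d_0$ and
$N\ge2$, and let the $V_B^0$ be as above. Then the following assertions hold for
Lebesgue almost every $(\Lambda_2,\dots,\Lambda_N)$.
\begin{enumerate}
\item For every partition $a$ of $\{1,\dots,N\}$ the wave operators
\[
\Omega_a^\pm=\operatorname*{s-lim}_{t\to\pm\infty}\e^{\ii tH}\e^{-\ii tH_a}
\]
exist, and for either sign we have the orthogonal decomposition
\[
\ell^2\bigl((\Z^d)^N\bigr)=\bigoplus_a\Ran\bigl(\Omega_a^\pm P_a\bigr).
\]
\item If $N\ge3$, then for every $K\in\T^d$ the fiber $H(K)$ has no singular
continuous spectrum. The number of its eigenvalues, counted with multiplicity and
including embedded ones, is bounded uniformly in $K$.
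\item There is $C$ such that for all $j$, all $y,y'\in\Z^d$ and all $t\in\R$
\[
\bigl\|1_{\{x_j=y\}}\e^{-\ii tH}1_{\{x_j=y'\}}\bigr\|\le C\jb t^{2-d/40}.
\]
\end{enumerate}
\end{theorem}

Thus completeness is a prevalent property, in the sense of \cite{HSY}, in the space
of interactions satisfying \eqref{eq:decay}. The added terms in \eqref{eq:V} respect
permutations, so the theorem applies to bosons and fermions by restriction. Suppose
that $\Lambda_2,\Lambda_3,\dots$ are chosen independently with absolutely continuous
laws, whose supports may be as small as we please. Then almost surely the conclusions
hold for all $N$ at once, and we have completeness on the whole Fock space.

The theorem has two limitations. It does not decide completeness for a prescribed
interaction, such as a pure pair potential with all $\Lambda_n=0$. It also says nothing
about low dimensions. We have chosen all exponents for ease of checking, and they give
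the very large value $d_0=2\cdot10^6$. From now on $d\ge d_0$.

\subsection{A deterministic criterion}

Write $U_a(t)=\e^{-\ii tH_a}$ and $U_S(t)=\e^{-\ii tH_S}$. For partitions, $a\le b$
means that $a$ refines $b$, and $\vee,\wedge$ are the corresponding lattice
operations. We write $B\subset a$ if the set $B$ lies in one cluster of $a$.

Expand $U_S(t)$ in the norm convergent Dyson series in the $V_B$. A term
\emph{generates} the finest partition $a$ such that $B\subset a$ for all its factors
$V_B$. Let $\Uc_a(t)$ be the sum of the terms generating $a$, and call
$\Uc_S=\Uc_{\{S\}}$ the \emph{connected propagator}. With the M\"obius function $\mu$
of the lattice of partitions we have
\begin{equation}\label{eq:mob}
U_b=\sum_{a\le b}\Uc_a,\qquad
\Uc_b=\sum_{a\le b}\mu(a,b)U_a=\prod_{A\in b}\Uc_A .
\end{equation}
In particular, $\Uc_b(t)$ is bounded uniformly in $t$.

For distinct particles $i,i'$ and $y\in\Z^d$ we call the projection
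$\delta_{ii'}^y=1_{\{x_i-x_{i'}=y\}}$ a \emph{contact}. If $Z$ and $Z'$ act on
$\mathcal H_A$ and $\mathcal H_{A'}$ with $A\cap A'=\emptyset$, we set
\[
[Z]=\sup\bigl\|1_{\{x_j=y\}}Z1_{\{x_i=y'\}}\bigr\|,\qquad
[Z,Z']=\sup\bigl\|\delta_{jj'}^{y}ZZ'\delta_{ii'}^{y'}\bigr\|.
\]
The suprema are over $i,j\in A$, $i',j'\in A'$ and $y,y'\in\Z^d$. (No commutators
occur in this paper.) Put
\[
M=d/40,\qquad J=3d.
\]
A \emph{line} on $A$ with data $(\sigma,m,s,s')$ is an operator
\begin{equation}\label{eq:line}
Z=U_{e'}(s')\,\Uc_A(\sigma)^{mJ}\,U_e(s),
\end{equation}
where $e,e'$ are partitions of $A$, $\sigma\ge1$, $s,s'\ge0$, and $m\ge1$ is an integer.

\begin{definition}
Condition $(\mathrm D_n)$ holds if for every $\Gamma\ge1$ there is $C$ such that
\[
[Z]\le C\sigma^{-M},\qquad [Z,Z']\le C\sigma^{-M}
\]
for all lines $Z$ on sets $A$ with $2\le|A|\le n$ whose data satisfy $m\le\Gamma$ and
$s,s'\le\Gamma\sigma$, and for all lines $Z'$ with the same data on sets $A'$ disjoint
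from $A$ with $|A'|\le|A|$.
\end{definition}

Condition $(\mathrm D_1)$ is void, and $(\mathrm D_n)$ involves only the $V_B$ with
$|B|\le n$.

\begin{theorem}\label{thm:det}
Condition $(\mathrm D_{N-1})$ implies assertions 1 and 2 of Theorem~\ref{thm:main},
and $(\mathrm D_N)$ implies assertion 3.
\end{theorem}

\begin{theorem}\label{thm:gen}
Let $2\le n\le N$, and fix $\Lambda_2,\dots,\Lambda_{n-1}$ such that
$(\mathrm D_{n-1})$ holds. Then $(\mathrm D_n)$ holds for almost every $\Lambda_n$.
\end{theorem}

These theorems are proved in Sections~\ref{sec:det} and \ref{sec:gen}, respectively.
The constants $C,c>0$ below may depend on $d$, $N$, $\Gamma$ and the interaction. The
exponents of the power bounds depend only on $d$.

\section{Proofs for the deterministic criterion}\label{sec:det}

\subsection{Connected propagators}

Let $b$ and $\pi$ be partitions of $S$ with $b\not\le\pi$. If all $V_B$ with
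$B\not\subset\pi$ are switched off, no Dyson term generates $b$. Hence
$\sum_{a\le b}\mu(a,b)U_{a\wedge\pi}=0$. Subtracting this from \eqref{eq:mob} and
using Duhamel's formula, we get
\begin{equation}\label{eq:cut}
\Uc_b(t)=-\ii\sum_{a\le b}\mu(a,b)\sum_{B\subset a,\ B\not\subset\pi}
\int_0^tU_{a\wedge\pi}(s)V_BU_a(t-s)\dd s.
\end{equation}
The same identity holds with the three factors in reverse order. An interaction can
always be resolved into contacts, since for distinct $i,i'\in B$
\begin{equation}\label{eq:sum}
\sum_y\delta_{ii'}^y=1,\qquad
\sum_y\bigl(\|\delta_{ii'}^yV_B\|+\|V_B\delta_{ii'}^y\|\bigr)<\infty .
\end{equation}

Let $Z,Z',Z''$ act on disjoint sets $A\ni i,j$, $A'\ni i'$ and $A''\ni j'$. Then
\begin{equation}\label{eq:tree}
\bigl\|\delta_{jj'}^yZZ'Z''\delta_{ii'}^{y'}\bigr\|\le[Z]\,\|Z'\|\,\|Z''\|.
\end{equation}
Indeed, the operator equals $Z'(\delta_{jj'}^yZ\delta_{ii'}^{y'})Z''$, and the middle
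factor is diagonal in $x_{i'}$ and $x_{j'}$.

Let $|S|\ge2$. Sorting the connected Dyson terms by the factor at which they first
become connected, read from either end, gives the Weinberg--van Winter equations
\begin{equation}\label{eq:W}
U_S(t)-D(t)=\Uc_S(t)=\int_0^tU_S(t-u)I_S(u)\dd u=\int_0^tI'_S(u)U_S(t-u)\dd u.
\end{equation}
Here $D(t)$ is a linear combination of the $U_a(t)$ with $a$ proper, and
\[
I_S(u)=-\ii\sum_{a,B}V_B\Uc_a(u),\qquad I_S'(u)=-\ii\sum_{a,B}\Uc_a(u)V_B.
\]
The sums are over proper partitions $a$ of $S$ and sets $B\subset S$ meeting every
cluster of $a$.

\begin{lemma}\label{lem:speed}
For any sets of configurations $E,F$ and any $R>0$
\begin{align}\|1_EU_a(t)1_F\|&\le\e^{C|t|-c\operatorname{dist}(E,F)},\label{eq:speed1}\\
\|\Uc_S(t)1_{\{\rho_S\ge R\}}\|+\|I_S(t)1_{\{\rho_S\ge R\}}\|&\le C\e^{C|t|-cR}.
\label{eq:speed2}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{eq:decay} and Schur's test, $\|\e^{\alpha f/2}H_a\e^{-\alpha f/2}\|\le C$
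for all bounded real $1$-Lipschitz functions $f$. This gives \eqref{eq:speed1}.

The set $\{\rho_S\ge R\}$ is a disjoint union of sets $F_\pi$, indexed by two-cluster
partitions $\pi$, such that on $F_\pi$ the two clusters are at distance at least
$R/|S|$. If $B\not\subset\pi$, then $\|V_BU_e(s)1_{F_\pi}\|\le C\e^{C|s|-cR}$ for
every partition $e$. By the reversed form of \eqref{eq:cut} the same bound holds for
$\Uc_a(s)1_{F_\pi}$ if $a\not\le\pi$. This covers $\Uc_S$, and in each term of $I_S$
either $a\not\le\pi$ or $B\not\subset\pi$.
\end{proof}

For a single particle, the Bessel function bound $|J_\nu(t)|\le C|t|^{-1/3}$, which is
uniform in $\nu\in\Z$, gives
\begin{equation}\label{eq:free1}
[U_{\{i\}}(t)]\le C\jb t^{-d/3}.
\end{equation}
The relative motion of two free particles degenerates at some total quasi-momenta,
since
\[
\Theta(k)+\Theta(K-k)=4d-4\sum_\mu\cos(K_\mu/2)\cos(k_\mu-K_\mu/2).
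\]
Let $\mathcal Z_\sigma$ be the set of $K$ such that $|\cos(K_\mu/2)|\le\sigma^{-1/10}$
for at least $d/2$ indices $\mu$, and put $\chi_A=1_{\mathcal Z_\sigma}(K_A)$. Then
$|\mathcal Z_\sigma|\le C\sigma^{-2M}$, and the Bessel bound gives
\begin{equation}\label{eq:free2}
\bigl\|\delta_{ij}^yU_{\{i\}}(t)U_{\{j\}}(t)(1-\chi_{\{i,j\}})\delta_{ij}^{y'}\bigr\|
\le C\bigl(|t|\sigma^{-1/10}\bigr)^{-d/6}.
\end{equation}
If $\delta=\delta_{ii'}^y$ with $i\in A$ and $i'\notin A$, then
$\delta\chi_A\delta=|\mathcal Z_\sigma|\delta$, so that
\begin{equation}\label{eq:exc}
\|\chi_A\delta\|\le C\sigma^{-M}.
\end{equation}

\subsection{Dispersive estimates}

Fix $\Gamma\ge1$, and let $\sigma\ge1$. A \emph{word} on $A$ is a product
\[
R=\Uc_{b_m}(\sigma)\cdots\Uc_{b_1}(\sigma),\qquad 1\le m\le\Gamma,
\]
where the $b_l$ are partitions of $A$ with $b_1\vee\dots\vee b_m=\{A\}$. A
\emph{coupling} for $A$ is an operator of one of the following two kinds:
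\begin{itemize}
\item a contact $\delta_{ii'}^y$ with $i\in A$ and $i'\notin A$;
\item $\Uc_b(\tau)$ with $0\le\tau\le\Gamma\sigma$, where $b$ is a partition of a set
$S\supset A$, and $A$ is not a union of clusters of $b$.
\end{itemize}
By \eqref{eq:cut} with $\pi=\{A,S\setminus A\}$, \eqref{eq:sum} and \eqref{eq:exc},
every coupling $X$ for $A$ satisfies
\begin{equation}\label{eq:exc2}
\|\chi_AX\|+\|X\chi_A\|\le C\sigma^{1-M}.
\end{equation}

The next lemma says that between two couplings a word may be replaced by a line or by
zero. The exponent in it does not depend on $|A|$.

\begin{lemma}\label{lem:word}
Assume $(\mathrm D_n)$. Let $|A|\le n$, let $R$ be a word on $A$ with $m$ factors,
and let $X,Y$ be couplings for $A$. Then there are $\epsilon\in\{0,1\}$ and operators
$R',R''$ on $\mathcal H_A$ such that
\[
R=\epsilon\,\Uc_A(\sigma/J)^{mJ}+R'+R'',\qquad
\|R'X\|+\|YR''\|\le C\sigma^{2-M}.
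\]
\end{lemma}

\begin{proof}
We use induction on $|A|$, for all $\Gamma$ simultaneously. The case $|A|=1$ is
trivial, and we may assume that $\sigma$ is large.

\smallskip\noindent\textit{1.}\quad
The Dyson series gives $\Uc_b(t+t')=\sum_{a\vee a'=b}\Uc_a(t)\Uc_{a'}(t')$. Hence $R$
is a sum of a bounded number of words
\[
w=\Uc_{a_{mJ}}(\sigma/J)\cdots\Uc_{a_1}(\sigma/J),
\]
indexed by distinct sequences $(a_l)$. At most one sequence has $a_l=\{A\}$ for all
$l$, and it gives the first term in the assertion.

For any other sequence choose a maximal non-empty interval of indices $p<l<q$, where
$0\le p<q\le mJ+1$, such that
\[
\pi=a_{p+1}\vee\dots\vee a_{q-1}=\{A_1,\dots,A_r\}
\]
is proper. We cannot have both $p=0$ and $q=mJ+1$. If $q\le mJ$, we put $w$ into $R'$,
and we shall prove that $\|wX\|\le C\sigma^{2-M}$. Otherwise $p\ge1$, and we put $w$
into $R''$. The bound on $\|Yw\|$ follows from the same argument with all products
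reversed.

So let $q\le mJ$. Put $Y_0=\Uc_{a_q}(\sigma/J)$. Put $X_0=\Uc_{a_p}(\sigma/J)$ if
$p\ge1$, and $X_0=X$ if $p=0$. By \eqref{eq:mob} it suffices to estimate
\begin{equation}\label{eq:sand}
Y_0R_1\cdots R_rX_0,
\end{equation}
where $R_l$ is a word on $A_l$ with $q-p-1$ factors. The $R_l$ commute.

\smallskip\noindent\textit{2.}\quad
By maximality $a_q\vee\pi=\{A\}$. Thus $Y_0$ is a coupling for every union of
clusters of $\pi$ other than $\emptyset$ and $A$. Call $A_l$ \emph{active} if $X_0$ is
a coupling for $A_l$. At least one cluster is active. We apply the induction
hypothesis to the active clusters one after another. With an error $O(\sigma^{2-M})$
in \eqref{eq:sand}, we may then assume that
\[
R_l=\Uc_{A_l}(\sigma/J^2)^{(q-p-1)J}\quad\text{for every active }A_l.
\]

Suppose $X_0=\Uc_b(\tau)$, with $b$ a partition of $S\supset A$. Expand it by
\eqref{eq:cut} for the partition consisting of $A_1,\dots,A_r$ and, if it is
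non-empty, $S\setminus A$. Each set $B$ that occurs meets two clusters of this
partition, and every $A_l$ that it meets is active. The propagator on $S\setminus A$
commutes with $Y_0$ and the $R_l$, and can be dropped. By \eqref{eq:sum} it remains to
show that
\begin{equation}\label{eq:goal}
\bigl\|Y_0R_1\cdots R_rU_e(s)\delta_{ii'}^{y'}\bigr\|\le C\sigma^{1-M}
\end{equation}
for $e\le\pi$ and $0\le s\le\Gamma\sigma$. Here, after relabeling, $i\in A_1$ with
$A_1$ active, and either $i'\notin A$, or $i'\in A_2$ with $A_2$ active. If $X_0$ is a
contact, \eqref{eq:sand} already has this form.

\smallskip\noindent\textit{3.}\quad
Let $i'\notin A$. Expand $Y_0$ by the reversed form of \eqref{eq:cut} for the
partition $\{A_1,A\setminus A_1\}$, and use \eqref{eq:sum}. The time integral costs a
factor $C\sigma$, and we are left with operators
$\delta_{jj'}^yZ_1Z''\delta_{ii'}^{y'}$. Here $j\in A_1$, $j'\in A\setminus A_1$, the
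operator $Z_1$ is a line on $A_1$, and $Z''$ is uniformly bounded and acts on
$A\setminus A_1$. By \eqref{eq:tree}, and $(\mathrm D_n)$ or \eqref{eq:free1}, their
norms are $O(\sigma^{-M})$.

Let $i'\in A_2$. Expand $Y_0$ in the same way for the partition consisting of $A_1$,
$A_2$ and the rest of $A$. This produces lines $Z_1,Z_2$ on $A_1,A_2$ with the same
data, followed by a contact. If that contact joins $A_1$ to $A_2$, the norm is at most
$C[Z_1,Z_2]$. If it joins $A_1$ or $A_2$ to the rest of $A$, then by \eqref{eq:tree}
the norm is at most $C[Z_1]$ or $C[Z_2]$. This proves \eqref{eq:goal}, unless
$|A_1|=|A_2|=1$.

\smallskip\noindent\textit{4.}\quad
In the remaining case put $\chi=\chi_{A_1\cup A_2}$. We may replace $Y_0$ by
$Y_0(1-\chi)$. Indeed, if $|A|\ge3$, then $\|Y_0\chi\|\le C\sigma^{1-M}$ by
\eqref{eq:exc2}. If $|A|=2$, then $\chi$ commutes with every factor of $w$, and
$\|w\chi X\|\le C\sigma^{1-M}$, so that the replacement can be made in Step~1.

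Now expand $Y_0$ as in Step~3. A contact between $A_1$ and $A_2$ contributes
$O(\sigma^{-M})$ by \eqref{eq:free2}. For a contact with the rest of $A$, we estimate
the term $1$ of $1-\chi$ as in Step~3, and the term $\chi$ by \eqref{eq:exc}.
\end{proof}

\begin{proposition}\label{prop:disp}
Assume $(\mathrm D_n)$, and let $|A|\le n$. Then for all $t\in\R$
\[
[\Uc_A(t)]\le C\jb t^{2-M}.
\]
If in addition $A'$ is disjoint from $A$, $|A'|\le n$ and $|A|+|A'|\ge3$, then
\[
[\Uc_A(t),\Uc_{A'}(t)]\le C\jb t^{2-M}.
\]
\end{proposition}

\begin{proof}
By taking adjoints and using uniform boundedness we may assume $t\ge J$. Apply
Lemma~\ref{lem:word} with $m=1$, $\sigma=t$ and with contacts $X,Y$, and then apply
$(\mathrm D_n)$ or \eqref{eq:free1} to the resulting lines. For the first bound we use
contacts with two auxiliary particles, on which no other operator acts. For the second
we apply the lemma to both $A$ and $A'$.
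\end{proof}

\subsection{Weighted estimates}

In this subsection $S$ is fixed, and we write $U,I,I',\rho$ for
$U_S,I_S,I'_S,\rho_S$. For later use we allow $V_S$ to be replaced by $V_S^0+gW_S$,
with $g$ in a bounded subset of $\mathbb C$. All estimates are uniform in $g$. Set
\[
G=\jb\rho^{-2000}\ \text{ if }|S|\ge3,\qquad G=\e^{-\alpha\rho}\ \text{ if }|S|=2.
\]
On each fiber $G$ is compact and injective.

\begin{lemma}\label{lem:weight}
Let $|S|=n\ge3$, and assume $(\mathrm D_{n-1})$. Let $a$ be proper and
$B\not\subset a$. Then on every fiber, with constants independent of $K$,
\begin{gather}
\|GU_a(t)G\|+\|V_BU_a(t)G\|\le C\jb t^{-20},\label{eq:K1}\\
\|I'(t)G^{-1}\|+\|G^{-1}I(t)\|\le C.\label{eq:K2}
\end{gather}
Moreover, there are operators with $\|T_a(t)\|\le C\jb t^2$ and
$\|T(t)\|\le C\jb t^{-19}$ such that
\begin{equation}\label{eq:K3}
I'(t)G^{-1}=\sum_{a\ \mathrm{proper}}U_a(t)GT_a(t)+T(t),
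\end{equation}
and there is $L$ such that
\begin{equation}\label{eq:K4}
\int_0^\infty\|GI'(t)G^{-1}1_{\{\rho>L\}}\|\dd t\le\tfrac12 .
\end{equation}
If $|S|=2$, then \eqref{eq:K2} and \eqref{eq:K3} still hold, and \eqref{eq:K1} holds
uniformly for $\sigma\ge1$, $K\notin\mathcal Z_\sigma$ and $|t|\ge\sigma^{1/5}$.
\end{lemma}

\begin{proof}
If $|S|=2$, then $G^{-1}V_SG^{-1}$ is bounded by \eqref{eq:decay}, and the assertions
follow from this and \eqref{eq:free2}. Let $|S|\ge3$. The fibers of the propagators
and interactions are continuous in $K$, so it suffices to estimate norms on
$\mathcal H_S$.

\smallskip\noindent\textit{1.}\quad
Let $e$ be proper, and let $j,j'$ lie in different clusters $A,A'$ of $e$. Choose
$i\in A$. Choose $i'$ in a third cluster if there is one, and in $A'$ otherwise. By
Proposition~\ref{prop:disp}, together with \eqref{eq:tree} in the first case,
\[
\|\delta_{jj'}^y\Uc_e(t)\delta_{ii'}^{y'}\|\le C\jb t^{2-M}.
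\]
These operators are the entries of a block matrix indexed by $y,y'$. Therefore
\[
\|1_{\{|x_j-x_{j'}|\le R\}}\Uc_e(t)1_{\{\rho\le R\}}\|\le CR^d\jb t^{2-M},
\quad R\ge1.
\]
Take $R=\jb t^{1/100}$. Then the right-hand side is $O(\jb t^{-20})$. So are the norms
of $G1_{\{\rho>R\}}$ and, for $j,j'\in B$, of $V_B1_{\{|x_j-x_{j'}|>R\}}$. Summation
over $e\le a$ gives \eqref{eq:K1}.

\smallskip\noindent\textit{2.}\quad
Let $A\subsetneq S$, $|A|\ge2$ and $i\in A$. In a term $V_B\Uc_e(u)$ of $I_A(u)$, the
set $B$ meets both the cluster of $i$ and its complement. Hence \eqref{eq:sum} and
Proposition~\ref{prop:disp} give $\|I_A(u)1_{\{x_i=z\}}\|\le C\jb u^{2-M}$. In
\eqref{eq:W} we use this bound for $|u|\ge cR$ and \eqref{eq:speed2} for $|u|\le cR$,
with $c$ small. We obtain
\begin{equation}\label{eq:small}
\|\Uc_A(t)1_{\{\rho_A\ge R\}}1_{\{x_i=z\}}\|\le CR^{3-M},
\end{equation}
uniformly in $t$ and $z$.

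Now consider a term $\Uc_a(t)V_B1_{\{\rho\ge R\}}$ of $I'(t)1_{\{\rho\ge R\}}$. With
an error $O(\e^{-cR})$ we can insert the indicator of
$\{\rho\ge R/2,\ \rho_B\le R/6\}$ to the left of $V_B$. Since $B$ meets every cluster
of $a$, at each point of this set some $A\in a$ has $\rho_A\ge R/6$. Split the set
accordingly, choose $i\in B\cap A$ and $i'\in B\setminus A$, and apply \eqref{eq:sum}
and \eqref{eq:small}. The result is $\|I'(t)1_{\{\rho\ge R\}}\|\le CR^{3-M}$. The same
proof applies to $I(t)^*$. As $M-3>20\cdot2000$, dyadic summation gives
\begin{equation}\label{eq:K5}
\|I'(t)G^{-20}\|+\|G^{-20}I(t)\|\le C,
\end{equation}
which contains \eqref{eq:K2}.

\smallskip\noindent\textit{3.}\quad
Put $T(t)=I'(t)G^{-1}1_{\{G<1/\jb t\}}$. It is $O(\jb t^{-19})$ by \eqref{eq:K5}. The
rest of $I'(t)G^{-1}$ is a linear combination of the operators
\[
U_a(t)G\cdot(G^{-1}V_BG)G^{-2}1_{\{G\ge1/\jb t\}},
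\]
and $G^{-1}V_BG$ is bounded. This proves \eqref{eq:K3}. The integrand in
\eqref{eq:K4} is at most $C\jb t^{-18}$ by \eqref{eq:K1} and \eqref{eq:K3}, and at
most $C/L$ by \eqref{eq:K5}. Thus \eqref{eq:K4} holds for large $L$.
\end{proof}

\subsection{Completeness}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Assertion 3 follows from \eqref{eq:mob} and Proposition~\ref{prop:disp}, applied to
the cluster containing $j$. Now assume $(\mathrm D_{N-1})$, and let
$S=\{1,\dots,N\}$. We treat $t\to+\infty$. The other sign is the same, since
\eqref{eq:K1} and \eqref{eq:K3} hold for both signs of $t$.

\smallskip\noindent\textit{1.}\quad
Fix a fiber $K$. If $N=2$, assume that no component of $K$ equals $\pi$. Then
$K\notin\mathcal Z_\sigma$ for some $\sigma$, and \eqref{eq:K1} holds for all $t$ with
a constant depending on $K$.

Let $a$ be proper. By \eqref{eq:K1} the operator $H_a(K)$ is absolutely continuous,
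and $\Omega_a^+(K)$ exists by Cook's method. Let $\Pi$ be the projection onto the
orthogonal complement of the ranges of all these wave operators. It commutes with
$H(K)$, and its range contains all eigenvectors. We have $\Pi U_a(t)\to0$ strongly,
and Cook's estimate gives
\[
\|\Pi U_a(u)G\|\le\int_u^\infty\|(H-H_a)U_a(s)G\|\dd s\le C\jb u^{-19},\quad u\ge0.
\]
Hence $\|\Pi I'(u)G^{-1}\|\le C\jb u^{-17}$ by \eqref{eq:K3}. Let $\psi\in\Ran\Pi$.
Applying $\Pi$ to \eqref{eq:W}, we get
\begin{equation}\label{eq:rage}
\|\psi\|=\|\Pi U(t)\psi\|\le o(1)+C\int_0^t\jb u^{-17}\|GU(t-u)\psi\|\dd u
\end{equation}
as $t\to\infty$. If $\psi$ is also in the continuous subspace, the time average of the
right-hand side tends to $0$ by the RAGE theorem, and so $\psi=0$. Thus $\Pi$ is the
projection onto the pure point subspace of $H(K)$. In particular there is no singular
continuous spectrum.

For an eigenvector $\psi$, \eqref{eq:rage} gives $\|\psi\|\le C\|G\psi\|$. Hence
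$\|1_{\{\rho\le R\}}\psi\|\ge c\|\psi\|$, where $R$ and $c$ are independent of $\psi$,
and also of $K$ if $N\ge3$. By Bessel's inequality the number of eigenvalues is at
most $c^{-2}$ times the rank of $1_{\{\rho\le R\}}$ on a fiber. This proves
assertion 2.

\smallskip\noindent\textit{2.}\quad
Integrating over $K$, we find that the $\Omega_a^+$ exist on $\mathcal H_S$, and that
their ranges for proper $a$ span a dense subspace of $\Ran(1-P_S)$. The same holds for
every subsystem. For $b\le a$ the chain rule writes $\Omega_b^+$ as $\Omega_a^+$ times
a product of wave operators of the subsystems $A\in a$. By induction on $N$, the
closed subspaces $\Ran(\Omega_b^+P_b)$ therefore span a dense subspace of
$\mathcal H_S$.

It remains to check orthogonality. If $a\ne b$, we may assume that some $i,j$ lie in
one cluster of $a$ and in different clusters of $b$. For all $\varphi,\varphi'$ we
then have
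\[
\lim_{R\to\infty}\sup_t\|1_{\{|x_i-x_j|>R\}}U_a(t)P_a\varphi\|=0,\qquad
\lim_{t\to\infty}\|1_{\{|x_i-x_j|\le R\}}U_b(t)\varphi'\|=0.
\]
The first limit follows from the precompactness of orbits in a pure point subspace
and dominated convergence in the cluster momentum. The second follows from Step~1 in
the proof of Lemma~\ref{lem:weight}, or from \eqref{eq:K1} if $N=2$. Thus
$\langle U_a(t)P_a\varphi,U_b(t)P_b\varphi'\rangle\to0$, and assertion 1 is proved.
\end{proof}

\section{Proofs for generic interactions}\label{sec:gen}

\subsection{Absorbing potentials}

\begin{proposition}\label{prop:damp}
Let $|S|=n\ge2$ and $r\ge1$, and assume $(\mathrm D_{n-1})$. Replace $V_S$ by
$V_S^0+gW_S$. There is $C$ such that, whenever $\sigma\ge1$, $|g|\le r$ and
$\Imag g\le-\sigma^{-1/2}$, we have on every fiber $K\notin\mathcal Z_\sigma$
\[
\|\Uc_S(\sigma)^3\|\le C\sigma^{-1}.
\]
\end{proposition}

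\begin{proof}
Put $\gamma=-\Imag g$ and $\ell=\sigma^{1/5}$, and drop the subscript $S$. For $t\ge0$
the operator $U(t)$ is a contraction, and \eqref{eq:W} remains valid. On the fiber
define
\[
|\psi|_*=\Bigl(\int_0^\infty\|GU(t)\psi\|^2\dd t\Bigr)^{1/2}.
\]

\smallskip\noindent\textit{1.}\quad
We first show that
\begin{equation}\label{eq:kato}
|\psi|_*\le C\gamma^{-1/2}\|\psi\|.
\end{equation}
Differentiating $\|U(t)\psi\|^2$ gives
$2\gamma\int_0^\infty\|W^{1/2}U(t)\psi\|^2\dd t\le\|\psi\|^2$. For $n=2$ this is
\eqref{eq:kato}. For $n\ge3$ we use
\[
GU(t)\psi=GD(t)\psi+\int_0^tGI'(u)G^{-1}
\bigl(1_{\{\rho\le L\}}+1_{\{\rho>L\}}\bigr)GU(t-u)\psi\dd u,
\]
and take norms in $L^2(0,t_0)$. The first term contributes at most $C\|\psi\|$, by
\eqref{eq:K1} and the $TT^*$ argument. The part with $\rho\le L$ contributes at most
$C\gamma^{-1/2}\|\psi\|$, since $\|GI'(u)G^{-1}\|$ is integrable and $W\ge c$ there.
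By \eqref{eq:K4} the last part can be absorbed into the left-hand side. Letting
$t_0\to\infty$ proves \eqref{eq:kato}.

\smallskip\noindent\textit{2.}\quad
Let $\|\varphi\|\le1$, let $a$ be proper, and let $u\ge\ell$. Duhamel's formula reads
\[
U(t)U_a(u)G\varphi=U_a(t+u)G\varphi
-\ii\int_0^tU(t-s)(H_S-H_a)U_a(s+u)G\varphi\dd s.
\]
With \eqref{eq:K1}, \eqref{eq:kato} and Minkowski's inequality it gives
$|U_a(u)G\varphi|_*\le C\gamma^{-1/2}u^{-19}$. Then
$|I'(u)G^{-1}\varphi|_*\le C\gamma^{-1/2}u^{-17}$ by \eqref{eq:K3}.

Put $\psi_t=U(t)G\varphi$. For $t\ge\tau\ge\ell$ we have by \eqref{eq:W}
\[
\psi_t-\Uc(\tau)\psi_{t-\tau}=D(t)G\varphi+\int_\tau^tI'(u)\psi_{t-u}\dd u.
\]
Since $\|G\psi_{t-u}\|\le1$, it follows that
\begin{equation}\label{eq:old}
|\psi_t-\Uc(\tau)\psi_{t-\tau}|_*\le C\gamma^{-1/2}\ell^{-16}\le C\sigma^{-5/2}.
\end{equation}

\smallskip\noindent\textit{3.}\quad
By \eqref{eq:W} and \eqref{eq:K2}, for any $\psi$
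\begin{equation}\label{eq:new}
\|\Uc(\tau)\psi\|^2\le C\tau\int_0^\tau\|GU(s)\psi\|^2\dd s.
\end{equation}
Let $F(t)=|\psi_t|_*^2=\int_t^\infty\|G\psi_s\|^2\dd s$. Combining \eqref{eq:kato},
\eqref{eq:old} and \eqref{eq:new} with $\tau=\ell$, we get for $t\ge\ell$
\[
F(t)\le\beta\bigl(F(t-\ell)-F(t)\bigr)+C\sigma^{-5},\qquad\beta=C\sigma^{7/10}.
\]
We add $\beta F(t)$ to both sides and iterate. As $F(0)\le C\sigma^{1/2}$, we obtain
\[
F(\sigma)\le\Bigl(\frac\beta{1+\beta}\Bigr)^{\lfloor\sigma^{4/5}\rfloor}F(0)
+C\sigma^{-5}\le C\sigma^{-5}.
\]
Now \eqref{eq:old} with $\tau=\sigma$ gives $|\Uc(\sigma)\psi_s|_*\le C\sigma^{-5/2}$
for all $s\ge0$. By \eqref{eq:new},
\[
\|\Uc(\sigma)^2U(s)G\|\le C\sigma^{-2}.
\]
Finally we write the third factor as
$\Uc(\sigma)=\int_0^\sigma U(\sigma-u)G\cdot G^{-1}I(u)\dd u$ and use \eqref{eq:K2}.
\end{proof}

\subsection{Averaging over the hopping amplitudes}

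\begin{proof}[Proof of Theorem~\ref{thm:gen}]
Lines on fewer than $n$ particles do not involve $\Lambda=\Lambda_n$. It suffices to
fix an integer $\Gamma$, and to consider $\Lambda$ in the ball
$\mathcal B=\{\|\Lambda\|_2<r\}$ for a fixed integer $r$, where $\|\cdot\|_2$ is the
Hilbert--Schmidt norm. We also fix $A$ with $|A|=n$, the set $A'$, the partitions and
the integer $m$ in \eqref{eq:line}, and the particles $i,j,i',j'$. There are finitely
many such choices. All constants below are uniform on $\mathcal B$.

\smallskip\noindent\textit{1.}\quad
Describe an initial configuration of $A$ by $x_i$ and its class modulo translations,
and a final one by $x_j$ and its class. Then the line $Z$ is the convolution with an
operator valued kernel
\[
\check Z(z)=\int_{\T^d}\e^{\ii kz}Z(k)\dd k,\quad z\in\Z^d,
\]
where $Z(k)$ is the fiber of $Z$ up to unitary factors independent of the interaction.
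We treat $Z'$ likewise. The operator $\delta_{jj'}^yZZ'\delta_{ii'}^{y'}$ is the
convolution with the kernel $z'\mapsto\check Z(z'+z)\otimes\check Z'(z')$, where
$z=y-y'$. We must therefore bound
\[
X_0=\int_{\T^d}\e^{\ii kz}Z(k)\otimes Z'(K-k)\dd k
\]
uniformly in $z$ and $K$. The bound on $[Z]$ is included by also allowing the scalar
function $Z'(k)=1$.

Let $T\le\sigma\le2T$, where $T$ is a large power of $2$. Since $Z$ contains a factor
$\Uc_A(\sigma)$, Lemma~\ref{lem:speed} gives $\|\check Z(z)\|\le C\e^{CT-c|z|}$, and
the same holds for $Z'$. Thus $X_0=O(\e^{-T})$ unless $|z|\le CT$. Moreover, up to
$O(\e^{-T})$, $X_0$ is a trigonometric polynomial in $K$ of degree at most $CT$. By
Bernstein's inequality the supremum of its norm over $K$ is, up to $O(\e^{-T})$, at
most twice the maximum over a grid of $CT^d$ points. Finally, $X_0$ is uniformly
Lipschitz in $(\sigma,s,s')$, so these variables may be restricted to a grid of mesh
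$T^{-M}$.

Altogether we need to consider at most $CT^{2d+3+3M}\le CT^{3d}$ values of
$(z,K,\sigma,s,s')$, and they do not depend on $\Lambda$. Fix one of them.

\smallskip\noindent\textit{2.}\quad
The operator $Z(k)$ depends on $\Lambda$ only through the coefficient
$g=\phi_\Lambda(k)$ of $W_A$. Write it as $Z(k;g)$. It is entire in $g$, and uniformly
bounded for $\Imag g\le0$. Set
\[
Y(k;g)=1_{\{k\notin\mathcal Z_\sigma\}}\bigl(Z(k;g)-Z(k;-\ii)\bigr).
\]
For $g$ in a bounded subset of the closed lower half-plane we have
\begin{equation}\label{eq:Y1}
\|Y(k;g)\|\le C,\qquad\|Y(k;g)\|_2\le C\sigma .
\end{equation}
The second bound follows from Duhamel's formula, since $W_A$ is Hilbert--Schmidt on a
fiber. Since $J=3d$, Proposition~\ref{prop:damp} shows that
$\|Z(k;g)\|\le C\sigma^{-d}$ if $k\notin\mathcal Z_\sigma$ and
$\Imag g\le-\sigma^{-1/2}$. In particular,
\begin{equation}\label{eq:Y2}
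\|Y(k;g)\|\le C\sigma^{-d}\quad\text{if }\Imag g\le-\sigma^{-1/2}.
\end{equation}

If $Z'$ is a line on two or more particles, define $Y'$ in the same way. Otherwise
$Z'(k)$ is a scalar, and we put $Y'=Z'$. Let
\[
f(k,\Lambda)=\e^{\ii kz}Y(k;\phi_\Lambda(k))\otimes Y'(K-k),\qquad
X(\Lambda)=\int_{\T^d}f(k,\Lambda)\dd k.
\]
Then $\|X-X_0\|\le C(\sigma^{-d}+|\mathcal Z_\sigma|)\le C\sigma^{-M}$. Note that
$f(k,\Lambda)$ depends on $\Lambda$ only through $\phi_\Lambda(k)$ and, if $|A'|=n$,
through $\phi_\Lambda(K-k)$.

\smallskip\noindent\textit{3.}\quad
Put $p=120$ and $\omega(\Lambda)=(r^2-\tr\Lambda^2)^{pd}$. We claim that
\begin{equation}\label{eq:moment}
\int_{\mathcal B}\|X(\Lambda)\|^{2p}\omega(\Lambda)\dd\Lambda
\le C\sigma^{4+p^2/3-pd/12}.
\end{equation}
We have $\|X\|^{2p}\le\tr(X^*X)^p=\iint\Phi(\Lambda)\dd k\dd k'$, where the integral
is over $k^1,\dots,k^p,k'^1,\dots,k'^p\in\T^d$, and
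\[
\Phi(\Lambda)=\tr\prod_{l=1}^pf(k'^l,\Lambda)^*f(k^l,\Lambda).
\]
Fix these momenta, and write $v(k)=(\cos k_1,\dots,\cos k_d)$. Let $Q$ be the
orthogonal projection of $\R^d$ onto the complement of the span of the $2p$ vectors
$v(k'^l)$ and $v(K-k'^l)$. Then $Q\neq0$, and
\[
\phi_{\Lambda+\zeta Q}(k)=\phi_\Lambda(k)+\zeta\|Qv(k)\|^2,
\]
with the Euclidean norm on the right. Thus the adjoint factors in
$\Phi(\Lambda+\zeta Q)$ do not depend on $\zeta$, and $\Phi(\Lambda+\zeta Q)$ extends
to an entire function of $\zeta$.

We estimate two of the adjoint factors in the Hilbert--Schmidt norm, and all other
factors in the operator norm. By \eqref{eq:Y1}, for bounded $\zeta$ with
$\Imag\zeta\le0$,
\[
|\Phi(\Lambda+\zeta Q)|\le C\sigma^4\prod_{l=1}^p\|f(k^l,\Lambda+\zeta Q)\|
\le C\sigma^4 .
\]
Now integrate $\Phi\omega$ first along the chords of $\mathcal B$ parallel to $Q$, and
move each chord to $\Imag\zeta=-h$, where $h=\sigma^{-1/6}$. The polynomial $\omega$
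vanishes to order $pd$ at the ends of the chord, so the two vertical segments
contribute $O(\sigma^4h^{pd})$. On the shifted chord, \eqref{eq:Y2} applies to the
$l$th factor whenever $\|Qv(k^l)\|\ge h$. Hence
\[
\Bigl|\int_{\mathcal B}\Phi\omega\dd\Lambda\Bigr|
\le C\sigma^4\Bigl(h^{pd}
+\prod_{l=1}^p\bigl(\sigma^{-d}+1_{\{\|Qv(k^l)\|<h\}}\bigr)\Bigr).
\]

The set $\{\xi\in[-1,1]^d;\ \|Q\xi\|<h\}$ lies within distance $h$ of a subspace of
dimension at most $2p$. It is therefore covered by $Ch^{-2p}$ cubes of side $h$. The
preimage of each cube under $v$ has measure at most $Ch^{d/2}$. Since $Q$ depends only
on the $k'^l$, integration over the $k^l$ gives the bound $C\sigma^4h^{p(d/2-2p)}$.
This proves \eqref{eq:moment}.

\smallskip\noindent\textit{4.}\quad
By \eqref{eq:moment} and Chebyshev's inequality, the set where
$\|X(\Lambda)\|>\sigma^{-M}$ has $\omega\dd\Lambda$-measure at most
\[
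C\sigma^{4+p^2/3-pd/30}\le CT^{4804-4d}.
\]
The sum over the $CT^{3d}$ parameter values from Step~1 is $O(T^{4804-d})$, which is
summable over dyadic $T$. Since $\omega>0$ on $\mathcal B$, the Borel--Cantelli lemma
shows that for Lebesgue almost every $\Lambda\in\mathcal B$ the bounds in
$(\mathrm D_n)$ hold for all large $\sigma$. For bounded $\sigma$ they are trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For fixed $\Gamma$ and $C$, the inequalities in $(\mathrm D_n)$ define a closed set of
$(\Lambda_2,\dots,\Lambda_n)$. Hence the set where $(\mathrm D_n)$ holds is Borel. By
Theorem~\ref{thm:gen}, Fubini's theorem and induction on $n$, condition
$(\mathrm D_N)$ holds almost everywhere. Theorem~\ref{thm:det} then gives all three
assertions.
\end{proof}

\end{document}
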